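\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,esint}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{eg}[thm]{Example}
\newtheorem*{rmk}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\en}{\mathfrak{e}}
\newcommand{\dbar}{\bar\partial}
\DeclareMathOperator{\Tr}{Tr}

\title{A note on entire Yang-Mills-Higgs minimisers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the De Giorgi-Savin rigidity theorem fails in codimension three. For every $n\geq 5$, the $SU(2)$ Yang-Mills-Higgs energy on $\R^n$ has an entire minimiser which blows down to a multiplicity one plane, but is not the BPS monopole. There are also entire minimisers of density arbitrarily close to one whose blow-down is not unique.
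\end{abstract}

A basic expectation about diffuse approximations of minimal submanifolds is that \emph{an entire minimiser which looks like a multiplicity one plane from far away is exactly flat}. For the Allen-Cahn energy this is Savin's theorem \cite{Savin}\cite{Wang}, which holds in all dimensions and is the main step in his work on De Giorgi's conjecture. In codimension two it was proved for the abelian Higgs model by De Philippis, Halavati and Pigati \cite{DHP}: an entire solution whose density at infinity is close to that of one vortex has a unique blow-down, and if it is a minimiser then it is pulled back from $\R^2$. In codimension three the corresponding energy density is
\[
\en=|F_A|^2+|\nabla\Phi|^2,
\]
where $A$ is an $SU(2)$ connection, $\Phi$ is an adjoint Higgs field, and $|\Phi|^2=-\frac12\Tr\Phi^2$. The flat model is the BPS monopole on $\R^3$, with energy $4\pi$. Parise, Pigati and Stern \cite{PPS} proved $\Gamma$-convergence to the $(n-3)$-volume, and asked how far the correspondence with minimal submanifolds extends. Solutions concentrating on nondegenerate minimal submanifolds are constructed in \cite{Badran}, and large mass limits in special holonomy are studied in \cite{Li25}\cite{FO}, following \cite{DS}. To our knowledge, both the rigidity problem and the uniqueness of blow-downs have been open in every dimension $n\geq4$.

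\begin{rmk}
A smooth pair $(A,\Phi)$ on $\R^n$ is an \emph{entire minimiser} if no compactly supported change lowers its energy. It has \emph{mass one} if $|\Phi|\leq1$ and $\fint_{B_R}(1-|\Phi|)^2=O(R^{-2})$, as for the BPS monopole. We write
\[
\Theta(R)=\frac{1}{4\pi|B^{n-3}_R|}\int_{B_R}\en,\qquad \mu_R=R^3\en(R\,\cdot)\,d\text{Vol},\qquad J=-\frac1{4\pi}\Tr(\nabla\Phi\wedge F_A).
\]
A \emph{blow-down} $(\mu,T)$ is a weak limit, along a sequence $R\to\infty$, of the measures $\mu_R$ and of the pullbacks of $J$ under dilation by $R$, viewed as $(n-3)$-currents.
\end{rmk}

We answer both questions in the negative for all $n\geq5$. Write $\R^n=\R_t\times\C_x\times\C_y\times\R^{n-5}$, and let $\Gamma_u$ be the graph $\{y=0,\ t=u(x)\}$, suitably oriented and with multiplicity one.

\begin{thm}\label{main1}
For every $n\geq5$ there is an entire minimiser of mass one on $\R^n$ with $\Theta(R)\to1$, whose only blow-down is the plane $(4\pi\mathcal H^{n-3}|_{\Gamma_0},\Gamma_0)$, and which is not pulled back from $\R^3$. For $n=5$ its energy density is not invariant under any nonzero translation.
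\end{thm}

\begin{thm}\label{main2}
For every $n\geq5$ and $\tau>0$ there are $\delta>0$ and an entire minimiser of mass one on $\R^n$, with $\limsup_{R\to\infty}|\Theta(R)-1|\leq\tau$, such that the following holds. The plane $(4\pi\mathcal H^{n-3}|_{\Gamma_0},\Gamma_0)$ is a blow-down, and for every $u\in C^2(\C\setminus\{0\})$ satisfying
\begin{equation}\label{class}
|x|^{-1}|u|+|\nabla u|+|x||\nabla^2u|\leq\delta
\end{equation}
there is a blow-down with $T=\Gamma_u$.
\end{thm}

Thus a single minimiser has among its blow-down currents a continuum of different planes, as well as graphs which are not cones.

The mechanism has no counterpart in codimension one or two. Besides monopoles, the $SU(2)$ theory contains instantons, which live in codimension four. A ray of instantons in $\R^5$ costs energy $O(R)$ in $B_R$, against $R^2$ for a sheet of monopoles, so finitely many rays can end on the sheet without changing its blow-down. When about $\delta R$ rays are attached at distance $R$, they bend the sheet at that scale.

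The construction starts from an idea of Yang Li \cite{Li19}. He feeds a Fueter map into a monad with a nonstandard Hermitian structure, and solves Dirichlet problems on an exhaustion. This gives a Hermitian Yang-Mills (HYM) connection on the sheaf $\ker(x,y,z)$ over $\C^3$, with a line of instantons that its tangent cone connection at infinity does not detect. Theorem \ref{main1} comes from the same sheaf after the substitution $z=e^{2\zeta}$, which moves the singular point to infinity and turns a circle symmetry into the translation symmetry of a monopole. The new analytic ingredient is an a priori estimate which replaces the barrier function of \cite{Li19}, and allows Fueter maps of arbitrary growth. The blow-downs are then computed from the zero locus of one holomorphic section.

\section{Monopoles from a monad}

We first collect two general facts. Give $\C^3_{\zeta,x,y}$ the Euclidean K\"ahler form $\omega$, with $\zeta=t+is$. Let $E$ be the pullback of a rank 2 holomorphic bundle over $\C^2_{x,y}$ with a trivialisation of $\Lambda^2E$. All metrics $H$ on $E$ will satisfy $\det H=1$, and HYM means that the Chern curvature satisfies $\Lambda\F=0$. We write $\mathcal C=\frac12\Tr(\F\wedge\F)$, and use the analyst's Laplacian. If $H$ is independent of $s$, then in an $s$-independent special unitary frame the Chern connection is $A+\Phi\,ds$, for a pair $(A,\Phi)$ on $\R^5$.

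\begin{lem}\label{reduction}
If $H$ is an $s$-independent HYM metric over $\C^3$, then $(A,\Phi)$ and its pullbacks to $\R^n$ are entire minimisers, $|\Phi|$ is subharmonic, and
\begin{equation}\label{energy}
\en\,d\mathrm{Vol}_{\C^3}=\mathcal C\wedge\omega,\qquad 4\pi J=\iota_{\partial_s}\mathcal C.
\end{equation}
\end{lem}

\begin{proof}
We have $\F=F_A+\nabla\Phi\wedge ds$, which gives $\en=|\F|^2$ and the formula for $J$. Every $SU(2)$ connection satisfies $|\F|^2d\text{Vol}\geq\mathcal C\wedge\omega$, with equality for HYM connections. The integral of $\mathcal C\wedge\omega$ over $B_R\times\R/2\pi\Z$ is unchanged by variations with compact support in $B_R$, so the pair is minimising. For $n>5$, restrict a competitor to the slices parallel to $\R^5$. Finally $\nabla^*\nabla\Phi=0$ by the Euler-Lagrange equation, so $|\Phi|$ is subharmonic.
\end{proof}

Part (ii) below is a rank 2 form of the Bott-Chern transgression \cite{BC}.

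\begin{lem}\label{section}
Let $\sigma\not\equiv0$ be a holomorphic section of $(E,H)$, and put $\psi=\log|\sigma|$, $\xi=|\nabla\sigma|/|\sigma|$.
\begin{itemize}
\item[(i)] If $H$ is HYM, then $\psi$ is subharmonic, and $\xi^2=\Delta\psi+2|\nabla\psi|^2$ where $\sigma\neq0$.
\item[(ii)] If $\sigma$ vanishes transversely along a curve $Z$, then as currents
\[
\mathcal C=4\pi^2[Z]+i\partial\dbar\eta,\qquad |\eta|\leq C\xi^2,
\]
for a $(1,1)$-form $\eta$ and an absolute constant $C$.
\end{itemize}
\end{lem}

\begin{proof}
Where $\sigma\neq0$, complete $e_1=\sigma/|\sigma|$ to a special unitary frame. Then $\nabla\sigma=|\sigma|(2\partial\psi\,e_1+\beta e_2)$ for a $(1,0)$-form $\beta$, so $\xi^2=2|\nabla\psi|^2+|\beta|^2$. If $\Lambda\F=0$ then $\nabla^*\nabla\sigma=0$, whence $\Delta\psi=\xi^2-2|\nabla\psi|^2\geq0$. This proves (i).

In this frame the connection matrix is $\left(\begin{smallmatrix}\alpha&-\bar\beta\\ \beta&-\alpha\end{smallmatrix}\right)$ with $\alpha=\partial\psi-\dbar\psi$. The curvature entry $\gamma=d\beta-2\alpha\wedge\beta$ has type $(1,1)$, so $\dbar(\beta\wedge\bar\beta)=\gamma\wedge\bar\beta$, and
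\[
\mathcal C=(d\alpha+\beta\wedge\bar\beta)^2-\gamma\wedge\bar\gamma,\qquad
\partial\dbar(\beta\wedge\bar\beta)=\gamma\wedge\bar\gamma-2d\alpha\wedge\beta\wedge\bar\beta.
\]
Also $(d\alpha)^2=-4\partial\dbar(\partial\psi\wedge\dbar\psi)$. Hence away from $Z$,
\[
\mathcal C=i\partial\dbar\eta,\qquad \eta=i(4\partial\psi\wedge\dbar\psi+\beta\wedge\bar\beta)=i|\sigma|^{-2}\langle\nabla\sigma\wedge\nabla\sigma\rangle.
\]
At distance $d$ from $Z$ we have $\eta=O(d^{-2})$ and $\nabla\eta=O(d^{-3})$. By Stokes' formula on tubes, $\mathcal C-i\partial\dbar\eta$ is a closed $(2,2)$-current of order zero supported on $Z$, hence a locally constant multiple of $[Z]$. The multiple is determined by the flux of $\dbar\eta$ through small linking spheres. By scaling it can be computed for $\sigma=(z_1,z_2)$ in the flat bundle over $\C^2$, where $i\partial\dbar\eta=\Delta|z|^{-2}d\text{Vol}=-4\pi^2\delta_0$.
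\end{proof}

Our \emph{holomorphic data} are a polynomial $Q\not\equiv0$ and entire functions $a,b$ on $\C^2$, such that $Q,a,b$ have no common zero. Set
\[
E=\ker\big(\underline{\C^3}\xrightarrow{(Q,a,b)}\underline{\C}\big),
\]
and trivialise $\Lambda^2E$ by the cross product, $v\times v'=(v\wedge v')(Q,a,b)$. Over $\C^3$ the bundle $E$ is spanned by the holomorphic sections
\[
\sigma_+=e^{\zeta}(a,-Q,0),\qquad \sigma_-=e^{-\zeta}(-b,0,Q),\qquad \kappa=(0,b,-a),
\]
which satisfy
\begin{equation}\label{relations}
\begin{gathered}
Q\kappa+e^{-\zeta}b\,\sigma_++e^{\zeta}a\,\sigma_-=0,\\
\sigma_-\wedge\sigma_+=Q,\qquad \sigma_+\wedge\kappa=e^\zeta a,\qquad \kappa\wedge\sigma_-=e^{-\zeta}b.
\end{gathered}
\end{equation}

\begin{eg}
(Charge one) The following interpretation motivates the construction, and is not used in the proofs. Framed charge one monopoles on $\R_t\times\C_y$ correspond to rational maps $q/(y-y_0)$, with centre at $(\frac12\log|q|,y_0)$ \cite{D84}\cite{Hurtubise}. If $Q=y$ and $a,b$ depend only on $x$, our data encode the meromorphic \emph{Fueter map} $y_0=0$, $q=b(x)/a(x)$. For $a=1$, $b=x$ we have $E\simeq\ker(x,y,e^{2\zeta})$, and the monopoles lie along $t=\frac12\log|x|$. As $t\to-\infty$ this funnel closes up into a ray of instantons of scale $e^t$, which is the scale $|z|^{1/2}$ of \cite{Li19}. Such spikes are familiar from brane physics \cite{CM}, and Nitta \cite{Nitta} describes instanton strings ending on a monopole sheet within the effective theory of a vortex.
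\end{eg}

By (\ref{relations}), the sections $(\kappa,\sigma_+,\sigma_-)$ identify $E$ with the cohomology of the monad
\[
\underline\C\xrightarrow{(Q,\ e^{-\zeta}b,\ e^\zeta a)^t}\underline{\C^3}\longrightarrow0.
\]
Given a ball $B_R\subset\R^5$ and a parameter $c\in\R$, put $L=2\sup_{B_R}|Q|$ and give $\underline{\C^3}$ the \emph{nonstandard Hermitian structure}
\[
\text{diag}(h_0,\ Le^{c},\ Le^{-c}),\qquad h_0=\frac{L\,(e^{2t-c}|a|^2+e^{c-2t}|b|^2)}{L^2-|Q|^2}.
\]
The quotient metric $H^0_{R,c}$ on $E$ is our \emph{ansatz}. It is independent of $s$, because $\sigma_\pm$ depend on $s$ only through a phase. By the Cauchy-Binet formula its dual has determinant
\[
\frac{|Q|^2}{L^2}+\frac{e^{2t-c}|a|^2+e^{c-2t}|b|^2}{Lh_0}=1,
\]
and by the definition of a quotient metric
\begin{equation}\label{ansatzbound}
|\sigma_\pm|^2\leq Le^{\pm c}.
\end{equation}

\section{From the ansatz to an entire solution}

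We use three standard results on HYM metrics.
\begin{itemize}
\item On a holomorphic bundle over a compact connected K\"ahler manifold with nonempty boundary, any smooth boundary metric extends uniquely to a HYM metric. For two HYM metrics, $\Tr(H^{-1}H')$ is subharmonic \cite{D92}.
\item HYM metrics which are locally uniformly equivalent to a fixed smooth metric are bounded in $C^\infty_{loc}$ (\cite{BS}, see also \cite[Appendix C]{JW}).
\item There is $\epsilon_0>0$ such that a smooth Yang-Mills connection on $B_4\subset\R^6$ with $\int|\F|^2\leq\epsilon_0$ has $|\F|\leq1$ on $B_1$ \cite{Nakajima}.
\end{itemize}
Exhaustion arguments of the kind below appear in \cite{NiRen}\cite{Li19}, and for monopoles on $\R^3$ in \cite{Jarvis}.

Let $H_{R,c}$ be the HYM metric over $\bar B_R\times\R/2\pi\Z$ with boundary value $H^0_{R,c}$. By uniqueness it is independent of $s$ and has determinant one. Applying the maximum principle to $\Tr(H_{R,c}^{-1}H_{R,c'})$ shows that it depends continuously on $c$ in $C^0$. Consider the $s$-independent functions
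\[
\psi_\pm=\log|\sigma_\pm|,\qquad \xi_\pm=\frac{|\nabla\sigma_\pm|}{|\sigma_\pm|},\qquad \theta=\psi_++\psi_--\log|Q|.
\]
Since $\sigma_-\wedge\sigma_+=Q$,
\begin{equation}\label{angle}
e^{-2\theta}=1-\frac{|\langle\sigma_+,\sigma_-\rangle|^2}{|\sigma_+|^2|\sigma_-|^2},
\end{equation}
and in particular $\theta\geq0$. The $\psi_\pm$ are subharmonic, so (\ref{ansatzbound}) also holds for $H_{R,c}$. Together these give
\begin{equation}\label{crude}
-\log\frac{L}{|Q|}\leq\psi_\pm-\tfrac12(\log L\pm c)\leq0.
\end{equation}

This controls the solution at the scale $R$. To descend to smaller scales, we use that $\sigma_+$ and $\sigma_-$ are \emph{almost orthogonal} wherever they vary slowly. Indeed $\partial_s\langle\sigma_+,\sigma_-\rangle=2i\langle\sigma_+,\sigma_-\rangle$, so $2|\langle\sigma_+,\sigma_-\rangle|\leq(\xi_++\xi_-)|\sigma_+||\sigma_-|$, and by (\ref{angle})
\begin{equation}\label{orthogonal}
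\xi_++\xi_-\leq1\quad\Longrightarrow\quad\theta\leq1.
\end{equation}

\begin{lem}\label{apriori}
There is $C$ depending only on $\deg Q$, such that for $R\geq C$, $p\in B_{R/2}$ and $1\leq r\leq R/8$,
\[
\fint_{B(p,r)}(r\xi_++r\xi_-+\theta)\leq C.
\]
\end{lem}

\begin{proof}
On any ball $B$ of radius $r$,
\begin{equation}\label{polynomial}
\fint_B\log\frac{\sup_B|Q|}{|Q|}+r\fint_B|\nabla\log|Q||\leq C.
\end{equation}
After scaling, this follows from the compactness of normalised polynomials of bounded degree, because the $L^1$ norm of a subharmonic function controls its interior $W^{1,1}$ norm.

For the rest of the proof balls are centred at $p$. Define
\[
P(r)=1+r\fint_{B_r}(|\nabla\psi_+|+|\nabla\psi_-|).
\]
By (\ref{crude}), (\ref{polynomial}) and the same interior estimate, $P(R/4)\leq C$. We claim there are constants $\lambda,\epsilon\in(0,\frac18)$ and $C_0$ such that for $r\leq R/4$,
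\begin{equation}\label{iteration}
P(r)\leq\epsilon r\quad\Longrightarrow\quad P(\lambda r)\leq\tfrac12P(r)+C_0.
\end{equation}

Write $P=P(r)$. Testing against a cutoff function, the positive measures $\Delta\psi_\pm$ have mass at most $Cr^3P$ on $B_{r/2}$. Lemma \ref{section}(i) and Cauchy-Schwarz give
\begin{equation}\label{xi}
\fint_{B_{r/2}}(\xi_++\xi_-)\leq CP/r\leq C\epsilon.
\end{equation}
By (\ref{orthogonal}), the function $(\theta-1)_+$ vanishes outside a subset of $B_{r/2}$ of relative measure at most $C\epsilon\leq\frac12$. The H\"older and Sobolev-Poincar\'e inequalities, with (\ref{polynomial}), now give
\begin{equation}\label{theta}
\begin{split}
\fint_{B_{r/2}}(\theta-1)_+&\leq C\epsilon^{1/5}\Big(\fint_{B_{r/2}}(\theta-1)_+^{5/4}\Big)^{4/5}\\
&\leq C\epsilon^{1/5}\,r\fint_{B_{r/2}}|\nabla\theta|\leq C\epsilon^{1/5}P.
\end{split}
\end{equation}
We test $\Delta\psi_++\Delta\psi_-=\Delta\theta+\Delta\log|Q|$ against a cutoff function. Both measures on the left are positive, so each of them satisfies the improved bound
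\[
\int_{B_{r/4}}\Delta\psi_\pm\leq Cr^3(1+\epsilon^{1/5}P).
\]
On $B_{r/4}$, split $\psi_\pm$ into the Newtonian potential of $\Delta\psi_\pm|_{B_{r/4}}$ and a harmonic function. The gradient of the potential has $L^1$ norm at most $Cr^4(1+\epsilon^{1/5}P)$ on this ball. The gradient of the harmonic part is therefore at most $CP/r$ on $B_{r/8}$. Hence
\[
P(\lambda r)\leq1+C\lambda P+C\lambda^{-4}(1+\epsilon^{1/5}P),
\]
and (\ref{iteration}) follows by choosing first $\lambda$ and then $\epsilon$.

Fix a constant $C_1\geq2C_0$ bounding $P(R/4)$. By induction $P(r_j)\leq C_1\leq\epsilon r_j$ for all the radii $r_j=\lambda^jR/4$ with $r_j\geq C_1/\epsilon$, so (\ref{xi}) and (\ref{theta}) hold at these radii. Every ball in the statement lies in some such $B_{r_j/2}$ of comparable radius, and the integrand is nonnegative.
\end{proof}

\begin{thm}\label{existence}
For any holomorphic data $(Q,a,b)$, the bundle $E$ has an $s$-independent HYM metric over $\C^3$, with
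\begin{equation}\label{growth}
|\sigma_\pm|(p)\leq(2+|p|)^C,\qquad p\in\R^5.
\end{equation}
The associated pair $(A,\Phi)$ is an entire minimiser of mass one.
\end{thm}

\begin{proof}
For fixed $R$, the number $\fint_{B_1}(\psi_+-\psi_-)$ is continuous in $c$, and by (\ref{crude}) it differs from $c$ by a bounded amount. Choose $c=c(R)$ so that it vanishes. By Lemma \ref{apriori},
\[
\fint_{B_1}\psi_\pm=\frac12\fint_{B_1}(\theta+\log|Q|)
\]
is bounded independently of $R$. Since $|\nabla\psi_\pm|\leq\xi_\pm$, the same Lemma and the Poincar\'e inequality on dyadic balls give $\fint_{B_r}|\psi_\pm|\leq C\log(2r)$ for $1\leq r\leq R/8$. By the mean value inequality (\ref{growth}) holds on $B_{R/16}$, uniformly in $R$.

On a fixed compact set, (\ref{relations}) now implies $\log|\kappa|\leq C-\log|Q|$. The left side is subharmonic and the right side is locally integrable, so $|\kappa|$ is locally bounded, uniformly in $R$. As $\sigma_\pm,\kappa$ span $E$ and the determinant is one, the metrics $H_{R,c(R)}$ are locally uniformly equivalent to a fixed metric. A subsequence converges smoothly to a HYM metric satisfying (\ref{growth}), and Lemma \ref{reduction} shows that $(A,\Phi)$ is minimising.

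It remains to check the mass. We have $\nabla_s\sigma_+=(\Phi+i)\sigma_+$ and $|\Phi\sigma_+|=|\Phi||\sigma_+|$, so $|1-|\Phi||\leq\xi_+$. By Lemma \ref{apriori}, the function $w=1-|\Phi|$ of the limit satisfies $\fint_{B(p,r)}|w|\leq C/r$ for all $p$ and all $r\geq1$. It is superharmonic, so letting $r\to\infty$ gives $0\leq w\leq1$. The measure $\nu=-\Delta w$ therefore satisfies $\nu(B(p,r))\leq Cr^2$ for all $r>0$. Since the averages of $w$ tend to zero, $w$ is the Newtonian potential of $\nu$. The part of $\nu$ outside $B_{2r}$ contributes $O(1/r)$ to $w$ on $B_r$. The potential of the remaining part has squared $L^2$ norm
\[
C\int_{B_{2r}}\int_{B_{2r}}\frac{d\nu(p)\,d\nu(p')}{|p-p'|}\leq Cr^3.
\]
Hence $\fint_{B_r}w^2\leq Cr^{-2}$.
\end{proof}

\section{The blow-downs}

From now on $Q=y$, and $a,b$ are nonzero entire functions of $x$ without common zeros. We take $(A,\Phi)$ from Theorem \ref{existence}. The blow-downs of its pullback to $\R^n$ are the products of its own blow-downs with $\R^{n-5}$, so we may work on $\R^5$.

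We recall two facts about subharmonic functions \cite[Section 3.2]{Hormander}. A sequence which is locally uniformly bounded above, and does not tend locally uniformly to $-\infty$, subconverges in $L^1_{loc}$ to a subharmonic function. If a continuous function is strictly larger than this limit on a compact set, then it eventually dominates the subsequence there (Hartogs' lemma).

\begin{prop}\label{blowdown}
Suppose that along a sequence $m\to\infty$,
\[
m^{-1}\log|a(mx)|\to u_a,\qquad m^{-1}\log|b(mx)|\to u_b
\]
in $L^1_{loc}(\C)$, with $u_a,u_b$ subharmonic. Put $U=\max(t+u_a,-t+u_b)$ and $u=\frac12(u_b-u_a)$. Then the blow-down along this sequence exists, and up to the orientation convention
\[
\mu=2\pi\,\Delta_{t,x}U\otimes\delta_{y=0},\qquad T=\partial\{y=0,\ t<u(x)\}.
\]
\end{prop}

\begin{proof}
Pull everything back under the dilation of $\C^3$ by $m$, and write
\[
f_+=e^{m\zeta}a(mx),\quad f_-=e^{-m\zeta}b(mx),\quad g=f_+-f_-,\quad \sigma=\sigma_++\sigma_-.
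\]
The relations (\ref{relations}) become
\begin{equation}\label{scaled}
my\,\kappa=-f_-\sigma_+-f_+\sigma_-,\qquad \sigma\wedge\kappa=g,\qquad \sigma_-\wedge\sigma=my.
\end{equation}
The zero locus of $\sigma$ is $Z_m=\{y=g=0\}$. It is cut out transversely, because $g$ and $\partial_\zeta g=m(f_++f_-)$ have no common zero.

The plurisubharmonic functions $m^{-1}\log|g|$ on $\C^2_{\zeta,x}$ are locally uniformly bounded above. They converge locally in measure to $U$, since $t+u_a\neq-t+u_b$ almost everywhere. So they converge in $L^1_{loc}$, and the Poincar\'e-Lelong formula gives
\begin{equation}\label{PL}
m^{-1}[Z_m]\to\frac i\pi\partial\dbar U\wedge[y=0].
\end{equation}

Let $D_\rho\subset\C^3$ and $D'_\rho\subset\C^2_{\zeta,x}$ be the closed polydiscs of radius $\rho$. We claim that for each $\rho$, the function $\xi=|\nabla\sigma|/|\sigma|$ satisfies
\begin{equation}\label{small}
\int_{D_\rho}\xi^2=o(m).
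\end{equation}
Choose a smooth function $W(\zeta,x)$ with $W>U$ on $D'_{3\rho}$. Below, $m$ is large depending on $W$, while the constants $C$ do not depend on $W$. On $D_{3\rho}$, Hartogs' lemma gives $|f_+|+|f_-|\leq e^{mW}$, and (\ref{growth}) gives $|\sigma_\pm|\leq m^C$. So $|\kappa|\leq m^Ce^{mW}/|y|$ by (\ref{scaled}). Now $|\kappa|$ is subharmonic and $1/|y|$ is locally integrable. Averaging over balls of radius $1/m$ gives $|\kappa|\leq m^Ce^{mW}$ on $D_{2\rho}$. The last two identities in (\ref{scaled}) then bound $\sigma$ from below:
\[
m^{-C}(|y|^2+h^2)^{1/2}\leq|\sigma|\leq m^C,\qquad h=m^{-2}|g|e^{-mW}.
\]
Here $h\leq1$, and $|\nabla h|\leq1$ by the Cauchy estimate on balls of radius $1/m$. With this value of $C$, the superharmonic function $w=C\log m-\log|\sigma|$ satisfies
\[
0\leq w\leq G,\qquad G=2C\log m-\tfrac12\log(|y|^2+h^2).
\]
We have $\int_{D_{2\rho}}G^2=O(\log^2m)$ and $|\nabla G|^2\leq(|y|^2+h^2)^{-1}$. Integrating first in $y$,
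\[
\int_{D_{2\rho}}|\nabla G|^2\leq C\int_{D'_{2\rho}}(1-\log h)\leq C\log m+Cm\int_{D'_{2\rho}}(W-m^{-1}\log|g|).
\]
Also $w\in W^{1,2}_{loc}$, because $\sigma$ vanishes transversely in real codimension four. Let $\chi$ be a cutoff function supported in the interior of $D_{2\rho}$ and equal to one on $D_\rho$. Testing $-\Delta w\geq0$ against $\chi^2(G-w)$ and against $\chi$ gives
\[
\|\chi\nabla w\|_{L^2}\leq\|\chi\nabla G\|_{L^2}+2\|G\nabla\chi\|_{L^2},\qquad \int\chi\,(-\Delta w)\leq C\log m.
\]
By Lemma \ref{section}(i), $\xi^2=-\Delta w+2|\nabla w|^2$, so
\[
\limsup_{m\to\infty}\,m^{-1}\int_{D_\rho}\xi^2\leq C\int_{D'_{2\rho}}(W-U).
\]
As $U$ is upper semicontinuous and locally integrable, the right side can be made arbitrarily small. This proves (\ref{small}).

Combining Lemma \ref{section}(ii), (\ref{PL}) and (\ref{small}),
\[
m^{-1}\mathcal C\to4\pi\,i\partial\dbar U\wedge[y=0].
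\]
On $\{y=0\}$ we have $i\partial\dbar U\wedge\omega=\frac12\Delta U\,d\text{Vol}$ and $\iota_{\partial_s}(i\partial\dbar U)=-\frac12d(\partial_tU)$, where $\partial_tU=\text{sign}(t-u)$. The result follows from (\ref{energy}).
\end{proof}

\subsection{A single ray of instantons}

\begin{proof}[Proof of Theorem \ref{main1}]
Take $a=1$ and $b=x$. Along every sequence $u_a=u_b=0$, so $U=|t|$. By Proposition \ref{blowdown} the only blow-down is $(4\pi\mathcal H^2|_{\Gamma_0},\Gamma_0)$, and $\Theta(R)\to1$.

We next show that the curvature is large near $p_t=(t,0,0)$ as $t\to-\infty$. The section $\sigma_-=e^{-\zeta}(-x,0,y)$ vanishes at $p_t$, so its derivative there does not depend on the connection, and $\nabla_x\sigma_-\wedge\nabla_y\sigma_-=e^{-2\zeta}$. Hence $|\nabla\sigma_-|(p_t)\geq C^{-1}e^{|t|}$. Let $K^2=1+\sup_{B(p_t,1)}|\F|$. The connection is Yang-Mills and $\nabla^*\nabla\sigma_-=0$, so
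\[
\Delta|\nabla\sigma_-|^2\geq-CK^2|\nabla\sigma_-|^2,\qquad \Delta|\sigma_-|^2=2|\nabla\sigma_-|^2
\]
on $B(p_t,1)$. The mean value and Caccioppoli inequalities at the scale $1/K$, together with (\ref{growth}), give $|\nabla\sigma_-|(p_t)\leq CK|t|^C$. Therefore
\begin{equation}\label{exponential}
\sup_{B(p_t,1)}|\F|\geq|t|^{-C}e^{2|t|},\qquad t\ll0.
\end{equation}
By $\epsilon$-regularity, the energy in $B(p_t,4)$ is bounded below by a positive constant for $t\ll0$.

Suppose $\en$ is invariant under translation by $v\neq0$. Then the blow-down measure is invariant under $\R v$, so $v$ is parallel to $\Gamma_0$. Among the balls $B(p_t+jv,4)$, with $-2R\leq t\leq-R$ and integers $|j|\leq R$, at least $C^{-1}R^2$ are disjoint. So $\mu_R$ gives a definite mass to a fixed compact subset of $\{t\leq-\frac12\}$, which contradicts the form of the blow-down. For $n>5$ it follows that the only translations preserving $\en$ are those of $\R^{n-5}$, so the pair is not pulled back from $\R^3$.
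\end{proof}

\subsection{Rays at sparse scales}

To prescribe the behaviour of $a$ and $b$ at many scales at once, we use a lacunary product of the kind familiar from Azarin's theory of limit sets \cite{Azarin}. Call a continuous subharmonic function $w$ on $\C$ \emph{$\delta$-admissible} if it vanishes near the origin, is harmonic and $O(\log|x|)$ near infinity, and satisfies $w\leq\delta|x|$.

\begin{lem}\label{lacunary}
Let $w_k,w_k'$ be $\delta$-admissible for $k\geq1$. There are $m_k\to\infty$ and entire functions $a,b$ without common zeros, such that $a(0)=b(0)=1$, $|a|,|b|\leq e^{3\delta|x|}$, and in $L^1_{loc}$
\[
m_k^{-1}\log|a(m_kx)|-w_k\to0,\qquad m_k^{-1}\log|b(m_kx)|-w'_k\to0.
\]
\end{lem}

\begin{proof}
By Liouville's theorem $w_k(x)=\int\log|1-x/z|\,d\nu_k(z)$, where $\nu_k=\frac1{2\pi}\Delta w_k$ has compact support in an annulus $\{r_k<|z|<1/r_k\}$. Approximate $\nu_k$ weakly by sums of atoms of mass $1/m$ in this annulus. This gives polynomials $P_{k,m}$ with $P_{k,m}(0)=1$, such that $w_{k,m}=m^{-1}\log|P_{k,m}|$ tends to $w_k$ in $L^1_{loc}$ as $m\to\infty$. The convergence is in $C^1$ on $\{|x|\leq r_k/2\}$, and $|w_{k,m}|\leq C_k\log|x|$ for $|x|\geq2/r_k$. So there is $\rho_k\geq k$ such that for all large $m$,
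\[
|w_{k,m}|\leq2^{-k}\delta|x|\quad\text{outside }S_k=\{r_k/2\leq|x|\leq\rho_k\},
\]
while $w_{k,m}\leq2\delta|x|$ on $S_k$ by Hartogs' lemma.

Choose $m_k$ inductively, so large that these bounds hold, that $m_kr_k/2>m_{k-1}\rho_{k-1}$, and that both
\[
w_{k,m_k}-w_k\qquad\text{and}\qquad m_k^{-1}\sum_{j<k}\log|P_{j,m_j}(m_kx/m_j)|
\]
have $L^1$ norm at most $1/k$ on $\{|x|\leq k\}$. Put $a(x)=\prod_kP_{k,m_k}(x/m_k)$. The $k$-th factor equals one at the origin, and its log modulus is at most $2^{-k}\delta|x|$ in absolute value on $\{|x|<m_kr_k/2\}$, so the product converges locally uniformly. The annuli $m_kS_k$ are disjoint, so $\log|a|\leq3\delta|x|$. The factors with index $j>k$ change $m_k^{-1}\log|a(m_kx)|$ by at most $2^{-k}\delta|x|$ on $\{|x|\leq k\}$, which proves the convergence.

Construct $b$ at the same time from the $w_k'$, with the same $m_k$, placing the atoms so that no zero is shared.
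\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
By cutting off on dyadic annuli and using separability, we find $u_k\in C^2_c(\C\setminus\{0\})$ with $|u_k|\leq\delta|x|$ and $|\Delta u_k|\leq C_2\delta/|x|$, such that every $u$ satisfying (\ref{class}) is the locally uniform limit of a subsequence. Here $C_2$ is an absolute constant. Let $w_k$ be the radial function which vanishes near the origin, with $\Delta w_k=2C_2\delta/|x|$ on an annulus containing the support of $u_k$, and $\Delta w_k=0$ elsewhere. Then $|\nabla w_k|\leq2C_2\delta$, and both $w_k$ and $w_k'=w_k+2u_k$ are $(2C_2+2)\delta$-admissible. Insert the pair $(0,0)$ infinitely often into the sequence $(w_k,w_k')$, and take $a,b$ from Lemma \ref{lacunary}.

Along the scales $m_k$ of the inserted pairs, Proposition \ref{blowdown} gives the multiplicity one plane. Given $u$ as in (\ref{class}), choose a subsequence along which $u_k\to u$ and $w_k$ converges locally uniformly. Then $u_b-u_a=2u$, and the Proposition gives $T=\Gamma_u$.

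It remains to estimate the density. The subharmonic functions $R^{-1}\log|a(Rx)|$ and $R^{-1}\log|b(Rx)|$ vanish at the origin and are at most $C\delta|x|$. So any sequence $R\to\infty$ has a subsequence along which they converge in $L^1_{loc}$. The limits $u_a,u_b$ are at most $C\delta|x|$ and have nonnegative mean on $\{|x|\leq2\}$, so their $L^1$ norms on this disc are at most $C\delta$. Since $|U-|t||\leq|u_a|+|u_b|$, the Proposition shows that for every $\chi\in C_c^\infty(B_2)$,
\[
\Big|\int\chi\,d\mu-4\pi\int_{\Gamma_0}\chi\,\Big|\leq C\delta\|\chi\|_{C^2}.
\]
Apply this to fixed functions $\chi$ approximating the indicator function of $B_1$ from above and below, and then take $\delta$ small depending on $\tau$ and $n$.
\end{proof}

For $n=6,7$ our examples also solve the \emph{Calabi-Yau and $G_2$ monopole equations} of \cite{DS}. Let $\omega_1$ be the K\"ahler form of $\C^2$, and $\omega_2+i\omega_3=dx\wedge dy$. The HYM equation implies
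\[
F_A\wedge\omega_1=\pm*_5\nabla\Phi,\qquad F_A\wedge dt\wedge\omega_2=F_A\wedge dt\wedge\omega_3=0.
\]
Write $t_1=t$, and let $t_2,t_3$ be the extra coordinates. After possibly changing the sign of $\Phi$, these identities give $*\nabla\Phi=F_A\wedge\text{Re}\,\Omega$ and $F_A\wedge\omega'^2=0$ on $\R^6$, for $\omega'=dt_1\wedge dt_2+\omega_3$ and $\Omega=(dt_2-i\,dt_1)\wedge(\omega_1+i\omega_2)$. On $\R^7$ they give $*\nabla\Phi=F_A\wedge(\frac12\omega_1^2-\sum_{cyc}dt_j\wedge dt_k\wedge\omega_l)$. The rescalings of the minimiser in Theorem \ref{main2} satisfy the hypotheses of \cite[Theorem 1.2]{PPS} on the unit ball, and $\Gamma_u$ need not be minimal. So the limiting current of such monopoles need not be calibrated, which answers the last part of \cite[Question 1.7]{PPS}. This is consistent with \cite{Li25}, which assumes finite intermediate energy and fixed topology on an asymptotically conical manifold.

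Our method does not apply to $n=4$, where the monopole locus is a curve and cannot carry a holomorphic Fueter map. Moreover, by (\ref{exponential}) the curvature in Theorem \ref{main1} is unbounded. We do not know whether rigidity holds for $n=4$, or in higher dimensions under the extra assumption of bounded curvature.

\begin{thebibliography}{99}
\bibitem{Azarin} V. Azarin, \emph{Growth theory of subharmonic functions}, Birkh\"auser, 2009.
\bibitem{Badran} M. Badran, Nonabelian Higgs fields from minimal submanifolds, arXiv:2610.35837.
\bibitem{BS} S. Bando, Y.-T. Siu, Stable sheaves and Einstein-Hermitian metrics, in \emph{Geometry and analysis on complex manifolds}, World Scientific, 1994.
\bibitem{BC} R. Bott, S.-S. Chern, Hermitian vector bundles and the equidistribution of the zeroes of their holomorphic sections, Acta Math. 114 (1965).
\bibitem{CM} C. Callan, J. Maldacena, Brane dynamics from the Born-Infeld action, Nuclear Phys. B 513 (1998).
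\bibitem{DHP} G. De Philippis, A. Halavati, A. Pigati, Decay of excess for the abelian Higgs model, arXiv:2405.13953.
\bibitem{D84} S. Donaldson, Nahm's equations and the classification of monopoles, Comm. Math. Phys. 96 (1984).
\bibitem{D92} S. Donaldson, Boundary value problems for Yang-Mills fields, J. Geom. Phys. 8 (1992).
\bibitem{DS} S. Donaldson, E. Segal, Gauge theory in higher dimensions, II, Surv. Differ. Geom. 16 (2011).
\bibitem{FO} D. Fadel, G. Oliveira, Large mass limits of $G_2$ and Calabi-Yau monopoles: calibrated concentration, Higgs zeros, and abelianization, arXiv:2608.05128.
\bibitem{Hormander} L. H\"ormander, \emph{Notions of convexity}, Birkh\"auser, 1994.
\bibitem{Hurtubise} J. Hurtubise, Monopoles and rational maps: a note on a theorem of Donaldson, Comm. Math. Phys. 100 (1985).
\bibitem{JW} A. Jacob, T. Walpuski, Hermitian Yang-Mills metrics on reflexive sheaves over asymptotically cylindrical K\"ahler manifolds, Comm. Partial Differential Equations 43 (2018).
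\bibitem{Jarvis} S. Jarvis, Construction of Euclidean monopoles, Proc. London Math. Soc. 77 (1998).
\bibitem{Li19} Y. Li, A note on singular Hermitian Yang-Mills connections, arXiv:1906.10565.
\bibitem{Li25} Y. Li, The large mass limit of $G_2$ and Calabi-Yau monopoles, arXiv:2503.12075.
\bibitem{Nakajima} H. Nakajima, Compactness of the moduli space of Yang-Mills connections in higher dimensions, J. Math. Soc. Japan 40 (1988).
\bibitem{NiRen} L. Ni, H. Ren, Hermitian-Einstein metrics for vector bundles on complete K\"ahler manifolds, Trans. Amer. Math. Soc. 353 (2001).
\bibitem{Nitta} M. Nitta, Knotted instantons from annihilations of monopole-instanton complex, arXiv:1206.5551.
\bibitem{PPS} D. Parise, A. Pigati, D. Stern, Nonabelian Yang-Mills-Higgs and Plateau's problem in codimension three, arXiv:2502.07756.
\bibitem{Savin} O. Savin, Regularity of flat level sets in phase transitions, Ann. of Math. 169 (2009).
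\bibitem{Wang} K. Wang, A new proof of Savin's theorem on Allen-Cahn equations, J. Eur. Math. Soc. 19 (2017).
\end{thebibliography}

\end{document}
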